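\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[british]{babel}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[subsection]{Remark}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\def\AA{\mathbb A}\def\CC{\mathbb C}\def\FF{\mathbb F}\def\JJ{\mathbb J}
\def\QQ{\mathbb Q}\def\RR{\mathbb R}
\def\bbf{\mathbf b}\def\fbf{\mathbf f}\def\xbf{\mathbf x}
\def\Bcal{\mathcal B}\def\Fcal{\mathcal F}\def\Lcal{\mathcal L}
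\def\Ucal{\mathcal U}\def\Vcal{\mathcal V}\def\Wcal{\mathcal W}
\def\Gscr{\mathscr G}\def\EP{\mathrm{EP}}
\def\Hc{\mathrm H^*_c}

\title[A trace formula for Igusa varieties and shtukas]{A Lefschetz Trace Formula for Igusa Varieties and Shtukas over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Igusa varieties and moduli stacks of shtukas over function fields are in general not quasi-compact, and Hecke correspondences do not preserve their truncations. For every semisimple group we prove a Lefschetz trace formula for Hecke operators that are supercuspidal at one place. We deduce the simple trace formula conjectured by Hamacher and Kim when the characteristic does not divide the order of the Weyl group, and a corrected formula in all characteristics. As an application we prove the second basic identity for simply connected groups, for test functions with a supercuspidal and an Euler--Poincar\'e component.
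\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over number fields, the cohomology of Shimura varieties and Igusa varieties is related to automorphic forms in two steps. A Lefschetz formula turns the trace of a Frobenius-twisted Hecke operator into a count of fixed points, and this count is compared with the automorphic trace formula. Over function fields the first step is already a problem. The spaces are usually not quasi-compact, and their Harder--Narasimhan truncations are not Hecke-stable, so a Hecke operator does not even act on the cohomology of a truncation.

Drinfeld \cite{Dr} and L.~Lafforgue \cite{Laf} overcame this for Drinfeld's shtukas for $\mathrm{GL}_n$ by constructing modular compactifications. For Drinfeld modular varieties and for division algebras, Hecke-stable spaces of finite type are available \cite{Lau,LRS,Ngo}. For general groups, Ng\^o and Ng\^o~Dac \cite{NN} counted the regular elliptic fixed points, and Xue \cite{Xue} proved that the cuspidal cohomology of shtukas for split groups is finite-dimensional. Kazhdan and Varshavsky announced work on a cuspidal Deligne--Lusztig part of the cohomology (see \cite{Va05}), which to our knowledge has not appeared. Hamacher and Kim \cite{HK} constructed Igusa varieties for all reductive groups and computed their cohomology for division algebras of index less than the characteristic. For simply connected semisimple groups they conjectured a simple trace formula \cite[Conj.~10.8]{HK}.

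In this paper we prove a Lefschetz formula for all semisimple groups, for both kinds of spaces, and use it to settle that conjecture. Throughout, $F$ is a global function field of characteristic $p$ and $G$ is a connected semisimple group over $F$. Traces on cohomology are alternating sums.

\subsection*{The Lefschetz trace formula}
Let $X$ be either an Igusa variety $\Ig^{\bbf}_{G,\xbf}$ with constant coefficients, or the tower of moduli stacks of $G$-shtukas with fixed legs and intersection coefficients; see \S\ref{setup}.

\begin{thm}[\emph{cf.}~Cor.~\ref{cor-finite}, Thm.~\ref{th-lefschetz}]\label{main-A}
Let $\varphi$ be a test function that is supercuspidal at a place $v$ away from the legs. In the case of shtukas, assume that the legs lie over distinct closed points outside a finite set depending only on $\varphi$. Then $\varphi$ has finite rank on $\Hc(X)$. For every sufficiently large truncation $X^{<n}$ and all $s\gg0$, the trace of $\varphi\times\Fr^s$ on $\Hc(X)$ is the sum of the naive local terms at the fixed points in $X^{<n}$.
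\end{thm}

There is no condition on $p$, on the level, or on the supercuspidal representations involved.

\subsection*{The simple trace formula for Igusa varieties}
Now let $G$ be simply connected. The Igusa variety has an action of $\JJ=G(\AA^{\xbf})\times\prod_{x\in\xbf}J_{b_x}(F_x)$. Its Hecke fixed points are sorted by pairs $(b,a)$, where $b$ is a global isoshtuka and $a$ is an automorphism of it. Let $I$ denote the centraliser of $a$ in the automorphism group $J_b$.

\begin{thm}[\emph{cf.}~Thm.~\ref{th-elliptic}]\label{main-B}
Let $v\ne w$ be places outside $\xbf$. Let $\varphi=\varphi^w\varphi_{\EP,w}\in C_c^\infty(\JJ)$ be supercuspidal at $v$, where $\varphi_{\EP,w}$ is the Euler--Poincar\'e function. If $p$ does not divide the order of the Weyl group, then for $s\gg0$
\[
\tr\big(\varphi^{(s)}\mid \Hc(\Ig^{\bbf}_{G,\xbf})\big)=\sum_{(b,a)}\vol\big(I(F)\backslash I(\AA)\big)\,O^{\JJ}_a(\varphi^{(s)}),
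\]
the sum being over the pairs with $a$ semisimple and elliptic at $w$. Thus \cite[Conj.~10.8]{HK} holds for such $p$. For arbitrary $p$, the formula holds after adding finitely many terms attached to inseparable pairs.
\end{thm}

The extra terms cannot be omitted: as originally stated, the conjecture fails for an inner form of $\mathrm{SL}_{2p}$ (Rmk.~\ref{rmk-counterexample}). As explained in \cite[\S10]{HK}, the case $\bbf=1$ is the automorphic simple trace formula considered in \cite{Gro,GL}. We neither use nor prove the local conjecture on Euler--Poincar\'e orbital integrals recalled in \cite[Conj.~10.7]{HK}.

\subsection*{The second basic identity}
Suppose also that $\xbf\neq\emptyset$ and that $G$ is quasi-split at $\xbf$. Let $P=MN$ be the parabolic subgroup of $\prod_{x\in\xbf}G(F_x)$ defined by the Newton point of $\bbf$, so that $\prod_xJ_{b_x}(F_x)$ is an inner form of $M$.

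\begin{thm}[\emph{cf.}~Thm.~\ref{th-sbi}]\label{main-C}
Let $p$ be arbitrary, and let $\varphi=\varphi^{\xbf}\varphi_{\xbf}$ be as in Thm.~\ref{main-B}, with $\varphi_{\xbf}$ supported on regular semisimple elements. If $\varphi_{\xbf}^*$ is a transfer of $\varphi_{\xbf}$ to $M$ with regular semisimple support, then
\[
\tr\big(\varphi\mid \Hc(\Ig^{\bbf}_{G,\xbf})\big)=\sum_\pi m(\pi)\tr(\varphi^{\xbf}\mid\pi^{\xbf})\,\tr\big(\varphi^*_{\xbf}\mid(\pi_{\xbf})_N\otimes\delta_P^{-1}\big),
\]
where $\pi$ runs over the cuspidal representations of $G(\AA)$ and $m(\pi)$ is the multiplicity.
\end{thm}

This describes the character of the cohomology of the Igusa variety in terms of automorphic forms. It is the counterpart, for all simply connected groups, of \cite[Thm.~V.5.4]{HT} and \cite[Thm.~9.4]{HK}.

\subsection*{Method}
We first show that a supercuspidal projector kills the cohomology of a collar around the boundary of a large truncation. The mechanism, that horocycles are built from unipotent groups, goes back to \cite{Dr,Va04,Xue}. The main new step is in \S\ref{sect-lefschetz}. There we use this vanishing to modify the Hecke correspondence so that it does act on the truncation. The modification is supported on products $E_i\times Z_i$ of \emph{disjoint} Frobenius-stable closed subsets, so it creates no fixed points. Varshavsky's form of Deligne's conjecture then applies, and no modular compactification is needed.

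In \S\ref{sect-elliptic} we truncate each summand of the Euler--Poincar\'e function separately. The contribution of every conjugacy class then becomes an Euler characteristic of a subcomplex of the Tits building. This rests on a comparison of the unstable part of an affine building with the Tits building, in the manner of Quillen \cite{Gra}.

\section{Igusa varieties and moduli stacks of shtukas}

\subsection{Setup}\label{setup}
Let $F$ be the function field of a smooth projective geometrically connected curve $C/\FF_q$. Put $k=\overline\FF_q$ and $\breve F=F\otimes k$, with ad\`eles $\breve\AA$ and Frobenius $\sigma$. For $x\in|C|$ put $\breve F_x=F_x\hat\otimes_{\FF_q}k$, a finite product of fields. Fix $\ell\ne p$ and an isomorphism $\overline\QQ_\ell\cong\CC$. We work with perfect schemes and stacks, and pass to models locally of finite type when convenient.

Fix a parahoric model $\Gscr$ of $G$ over $C$. A \emph{level} is a subgroup $\breve K=\prod_x\breve K_x\subset G(\breve\AA)$ such that each $\breve K_x$ is a principal congruence subgroup of a parahoric defined over $F_x$, and $\breve K_x=\Gscr(\breve O_x)$ for almost all $x$. A level comes from a smooth affine model of $G$ with connected fibres. We write $\Bun_{\breve K}$ for the stack of torsors under this model.

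We treat two cases at once. In each, $\xbf\subset|C|$ is finite, a group $\JJ$ acts on the right on a scheme $X$ defined over some $\FF_{q^r}$, and $\Fcal$ is a $\JJ$-equivariant Weil complex.

\smallskip
\textbf{Case (Ig).} Let $\bbf=(b_x)\in G(\breve\AA)$ be trivial outside $\xbf$ and decent. Thus $(\bbf\sigma)^r=\fbf\sigma^r$, where $\fbf_x=(r\nu_x)(\varpi_x)$ and $\nu_x$ is the Newton point. Let $\JJ$ be the $\sigma$-centraliser of $\bbf$; the element $\fbf$ is central in it. Let $X$ be the perfection of $\Ig^\bbf_{G,\xbf}$ and $\Fcal=\overline\QQ_\ell$. For a level $\breve K$, let $\Omega$ be the $\breve K$-$\sigma$-conjugacy class of $\bbf$.

\smallskip
\textbf{Case (Sht).} Assume that $\Gscr$ is reductive at $\xbf$, and use only levels with $\breve K_x=\Gscr(\breve O_x)$ for $x\in\xbf$. For each $x\in\xbf$ fix one point $\bar x\in C(k)$ above it, and a Schubert variety in the affine Grassmannian at $\bar x$. Let $X$ be the perfect moduli space of shtukas with these legs and bounds and with infinite level away from $\xbf$. Let $\JJ=G(\AA^\xbf)$, and let $\Fcal$ be the pullback of the intersection complexes of the Schubert varieties. Let $\Omega\subset G(\breve\AA)$ be the preimage of the Schubert variety at each $\bar x$, and agree with $\breve K$ at the other points of $C(k)$.

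\smallskip
Put $K=\JJ\cap\breve K$. The Deligne--Mumford stack $X_K=X/K$ is of finite type over $\Bun_{\breve K}$, and
\begin{equation}\label{eq-points}
X_K(k)=G(\breve F)\backslash\{(b,g)\in G(\breve F)\times G(\breve\AA)\mid g^{-1}b\sigma(g)\in\Omega\}/\breve K .
\end{equation}
In case (Ig) it is the central leaf for the model attached to $\breve K$; see \cite{AH} and \cite[Prop.~4.14, Thm.~4.17]{HK}. Points of $X$ itself are given by pairs with $g^{-1}b\sigma(g)=\bbf$ in case (Ig), and with $g^{-1}b\sigma(g)$ trivial outside $\xbf$ in case (Sht).

The next lemma is a form of crystalline boundedness; \emph{cf.}~\cite[Thm.~10.1]{HV}.

\begin{lem}\label{lem-cutoff}
There is a level $\breve K_1\subset\breve K$, equal to $\breve K$ outside $\xbf$, with $\breve K_1\Omega=\Omega$.
\end{lem}
\begin{proof}
In case (Sht) take $\breve K_1=\breve K$. In case (Ig) fix $x\in\xbf$. Let $\Lambda$ be the Lie algebra of the parahoric and $\breve K(m)$ its $m$th congruence subgroup. The operator $1-\mathrm{Ad}(b_x)\sigma$ on $\Lambda[\varpi^{-1}]$ is surjective by Dieudonn\'e--Manin, hence open. So for some $c$ and all $m$, the image of $\varpi^{m-c}\Lambda$ contains $\varpi^m\Lambda$. By linearisation, for $m\gg c$ each element of $\breve K(m)b_x$ is $\sigma$-conjugate under $\breve K(m-c)$ to an element of $\breve K(m+1)b_x$. Iterating, we get $\breve K(m)b_x\subset\Omega_x$. Since $\breve K(m)$ is normal in $\breve K_x$, the lemma follows.
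\end{proof}

\subsection{Hecke operators}\label{hecke}
Fix a Haar measure on $\JJ$, and write $R_g$ for the action of $g$ on $X$. A function $\varphi\in C_c^\infty(\JJ)$ acts on $\Hc(X)=\varinjlim_K\Hc(X_K,\Fcal)$ by $\int\varphi(g)R_g^*\,dg$. This action commutes with the geometric Frobenius $\Fr$ over $\FF_{q^r}$. In case (Ig) we have $\Fr=R_\fbf$ \cite[\S6.12]{HK}, so $\varphi\times\Fr^s$ acts as the function $\varphi^{(s)}(g)=\varphi(g\fbf^{-s})$.

We need a relative version. Let $S$ be a $k$-scheme of finite type, and let $O_0\subset O$ be quasi-compact opens of $X_K\times S$. For $W=O\setminus O_0$ put
\[
\mathrm R(W)=\mathrm R\,\mathrm{pr}_{2!}(\mathrm{pr}_1^*\Fcal|_W),
\]
a complex on $S$. Let $W'=O'\setminus O_0'$ be a second such set and $\psi$ a $K$-bi-invariant function. Suppose that $Og^{-1}\subset O'$ and $O_0g^{-1}\subset O_0'$ for all $g\in\supp\psi$. Pullback and trace along the finite \'etale Hecke correspondences then define $\psi\colon\mathrm R(W)\to\mathrm R(W')$. These maps are compatible with convolution and with base change in $S$.

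Fix a place $v\notin\xbf$. We call $\varphi$ \emph{supercuspidal at $v$} if $\varphi=e_v*\varphi*e_v$ for an idempotent $e_v\in C_c^\infty(G(F_v))$ that is a finite sum of supercuspidal matrix coefficients. By Schur orthogonality, this holds whenever $\varphi_v$ is a matrix coefficient of a supercuspidal representation of finite length. For the unipotent radical $U$ of any proper parabolic subgroup of $G_{F_v}$ we have
\begin{equation}\label{eq-cusp}
\int_{U(F_v)}e_v(gug')\,du=0\qquad(g,g'\in G(F_v)).
\end{equation}
We take $K$ so small that $\varphi$ and $e_v$ are bi-invariant, and put $e=e_v\otimes\vol(K^v)^{-1}\mathbf 1_{K^v}$.

\section{Harder--Narasimhan truncation}

The first half of this section is the reduction theory of Harder \cite{Ha} and Behrend \cite{Beh}, arranged so that the base point in the building can vary.

\subsection{Degrees of parabolic subgroups}
Let $F'$ be the compositum of $\breve F$ with a finite Galois splitting field of $G$. Let $C'/k$ be its curve and $\AA'$ its ad\`eles, and extend $\sigma$ to $F'$. A Chevalley model gives a point $z_0$ in the product of the buildings $\Bcal(G,F'_y)$, $y\in C'(k)$. Let $\mathfrak B$ be the set of points that agree with $z_0$ for almost all $y$, and let $\dist$ be the sum of the local distances. Both $G(\AA')$ and the group $\mathscr A$ generated by $G(F')$, $\Gal(F'/\breve F)$ and $\sigma$ act isometrically on $\mathfrak B$.

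Let $\mathfrak g$ be the Lie algebra of the simply connected cover of $G$. The Moy--Prasad filtration at $z_y$ defines a valuation on $\wedge^d\mathfrak g(F'_y)$. If $z_y$ is the point $t\in X_*(T)_\RR$ of the apartment of a split torus $T$, and $(f_j)$ is the basis induced by a Chevalley basis, with weights $\mu_j$, then
\begin{equation}\label{eq-val}
\val_{z_y}\Big(\sum c_jf_j\Big)=\min_j\big(\mathrm{ord}_y(c_j)+\langle\mu_j,t\rangle\big).
\end{equation}
The degree at $z$ of a line $F'f\subset\wedge^d\mathfrak g(F')$ is $\sum_y\val_{z_y}(f)$. For a parabolic $Q\subset G_{F'}$ with unipotent radical $U_Q$, let $L_Q=\det\Lie U_Q$, and let $\chi_Q$ be the character of $Q$ on this line.

Given a Borel subgroup $B\supset T$, write $z_y=u_yt_y$ with $u_y\in U_B(F'_y)$ and $t_y$ in the apartment of $T$. Put $d_B(z)=\sum_yt_y$. If $P\supset B$ and $Q$ is the conjugate of $P$ by $u\dot\omega$, with $u\in U_B(F')$ and $\omega$ in the Weyl group, then
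\begin{equation}\label{eq-bruhat}
\deg(L_Q,z)\leqslant\langle\omega\chi_P,d_B(z)\rangle,\quad\text{with equality if }Q\supset B.
\end{equation}
Indeed, any $U_B$-translate of a basis vector still has coefficient $1$ on that vector, so \eqref{eq-val} applies.

Let $\Sigma$ be the set of $\Gal(F^s/F)$-orbits of simple roots, and $l=|\Sigma|$. A parabolic has \emph{type} $i\in\Sigma$ if its Levi factor omits exactly the simple roots in $i$. We write $\chi_i$ for its character and $m_i=\langle\chi_i,\rho^\vee\rangle$, a positive integer. Set
\[
\deg(Q,z)=m_i^{-1}\deg(L_Q,z),\qquad h_i(z)=\max_{Q\text{ of type }i}\deg(Q,z).
\]
The degrees are uniformly Lipschitz in $z$, and $h=(h_i)\colon\mathfrak B\to\RR^\Sigma$ is $\mathscr A$-invariant.

We call $z$ \emph{$c$-admissible} if it is fixed by $\Gal(F'/\breve F)$, lies within distance $c$ of $G(\AA')z_0$, and satisfies $\dist(z,b\sigma z)\leqslant c$ for some $b\in G(\breve F)$. Finally put
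\[
\Wcal_i(n,c)=\{t\in\RR^\Sigma\mid t_i\geqslant n-c,\ \ t_j\leqslant n+c\text{ for all }j\}.
\]

\begin{lem}\label{lem-deep}
Let $n$ be large in terms of $c$, and let $z$ be $c$-admissible with $h(z)\in\Wcal_i(n,c)$. There is a parabolic $Q=Q_i(z)$ of type $i$ with the following properties.
\begin{enumerate}
\item Every parabolic $Q'$ of any type $j$ with $\deg(Q',z)\geqslant h_j(z)-c$ shares a Borel subgroup with $Q$. In particular $Q'=Q$ if $j=i$.
\item For some Borel $B\subset Q$, we have $\langle\alpha,d_B(z)\rangle\geqslant n-O_c(1)$ for all roots $\alpha$ in $U_Q$.
\item Every $\theta\in\mathscr A$ with $\dist(z,\theta z)\leqslant c$ fixes $Q$. In particular $Q$ is defined over $\breve F$.
\item If $u\in U_Q(\AA')$ and $\dist(z,uz)\leqslant c$, then $h(uz)=h(z)$ and $\deg(Q,uz)=h_i(z)$.
\end{enumerate}
\end{lem}
\begin{proof}
By \cite[Satz~2.2.6]{Ha} there is a Borel $B$ such that $d=d_B(z)$ satisfies $\langle\alpha,d\rangle\geqslant-O_c(1)$ for all simple $\alpha$. By \eqref{eq-bruhat}, for each $P\supset B$ the largest degree of a conjugate of $L_P$ is $\langle\chi_P,d\rangle+O_c(1)$. Admissibility therefore shows that $d$ is Galois-invariant up to $O_c(1)$. Write $d-n\rho^\vee=\sum t_\beta\beta^\vee$. The hypothesis on $h(z)$ gives $t_\beta\leqslant O_c(1)$ for all $\beta$, and $t_\alpha=O_c(1)$ for $\alpha\in i$. Since $\langle\alpha,\beta^\vee\rangle\leqslant0$ for $\beta\neq\alpha$, we get $\langle\alpha,d\rangle\geqslant n-O_c(1)$ for $\alpha\in i$. Let $Q\supset B$ have type $i$; then (2) holds.

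Let $Q'$ be as in (1), in position $\omega$ relative to $B$. The weight $\chi_j-\omega\chi_j$ is a sum of simple roots. If one of them were in $i$, then \eqref{eq-bruhat} would give $m_j\deg(Q',z)\leqslant m_jh_j(z)-n+O_c(1)$, which is impossible. So only roots of the Levi factor $M$ of $Q$ occur. The $M$-dominant conjugate of $\omega\chi_j$ is then dominant, hence equal to $\chi_j$. We may thus take $\omega$ in the Weyl group of $M$, which proves (1).

Applying (1) with a larger constant gives (3). It also shows, in (4), that every $Q'$ of maximal degree at $z$ or at $uz$ shares a Borel with $Q$. Then $U_Q$ fixes $L_{Q'}$ pointwise, so $\deg(Q',uz)=\deg(Q',z)$.
\end{proof}

\subsection{The truncation}
Fix a base point $o\in\prod_x\Bcal(G,F_x)$ with rational coordinates, equal to the hyperspecial point of $\Gscr$ for almost all $x$. We view it in $\mathfrak B$. In case (Sht) we assume $o=z_0$ above $\xbf$. We take $\breve K$ small enough to fix $o$.

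For $\zeta=(b,g)\in X(k)$ put $h(\zeta)=h(go)$. The points $go$ are $c$-admissible for a fixed $c$. The function $h$ is invariant under $K$ and $\Fr$, and takes values in a lattice. Moreover $h(\zeta g')-h(\zeta)$ is bounded in terms of $\dist(o,g'o)$, for $g'\in\JJ$. Put $X^{<n}=\{h_j<n\text{ for all }j\}$.

\begin{lem}
The functions $h_i$ are upper semicontinuous, and $X^{<n}_K$ is quasi-compact. It is a separated scheme if $K$ is small in terms of $n$.
\end{lem}
\begin{proof}
The map $Q\mapsto L_Q$ is a closed immersion of the flag variety into $\mathbb P(\wedge^d\mathfrak g)$. Indeed, opposite root vectors have non-zero bracket in $\mathfrak g$, so the stabiliser of $\Lie U_Q$ is smooth. The valuations at $o$ define finitely many lattices in $\wedge^d\mathfrak g$ up to twist. The condition $h_i\geqslant t$ says that one of the associated vector bundles on $C'$ has a rank one subsheaf of prescribed degree whose generic fibre is some $L_Q$. Such subsheaves form a closed subscheme of a relative Quot scheme, so the condition is closed.

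On $X^{<n}$ the vector $d_B$ in the proof of Lem.~\ref{lem-deep} is bounded. Hence the vector bundle attached to any representation of the model has bounded Harder--Narasimhan polygon. The remaining assertions follow from \cite[Thm.~2.6, Thm.~3.15]{AH}; \emph{cf.}~\cite[Prop.~3.16, Cor.~4.24]{HK}.
\end{proof}

For $\zeta=(b,g)$ with $h(\zeta)\in\Wcal_i(n,c)$ and $n$ large, the parabolic $Q=Q_i(go)$ is $b\sigma$-stable by Lem.~\ref{lem-deep}(3). Hence $\mathrm q(\zeta)=g_v^{-1}Qg_v$ is a parabolic subgroup of $G_{F_v}$. The next lemma is the source of the disjointness used in \S\ref{sect-lefschetz}.

\begin{lem}\label{lem-constant}
Let $c>0$. In case (Sht) assume $\deg x>2cm_i$ for all $x\in\xbf$. For large $n$, the function $h_i$ is locally constant on $h^{-1}(\Wcal_i(n,c))$, and $\mathrm q$ is a continuous map from this set to the $F_v$-points of the flag variety.
\end{lem}
\begin{proof}
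Fix an arbitrarily small $K$. It suffices to show that $h_i$ and the $K_v$-orbit of $\mathrm q$ are constant along every smooth connected curve $T$ mapping to the given locus in $X_K$.

Let $\Vcal$ be the vector bundle on $C'\times T$ attached to the lattice $\{\val_o\geqslant0\}$ in $\wedge^d\mathfrak g$. After a finite cover of $T$, the parabolics of maximal degree at general points of $T$ form a family. It extends to a saturated rank one subsheaf $\Lcal\subset\Vcal$. As $C'\times T$ is a smooth surface, $\Lcal$ is invertible and $\Lcal\to\Vcal$ has only isolated zeros. So we get a parabolic $Q_t$ for every $t\in T(k)$, and
\begin{equation}\label{eq-family}
m_i\deg Q_t=\deg\Lcal_t+\sum_y\val_y f_y(t),
\end{equation}
where $f_y$ generates $\Lcal$ near $(y,t)$. By Lem.~\ref{lem-deep}(3), the generic fibre of $\Lcal$ is stable under $\Gal(F'/\breve F)$ and under the Frobenius of the shtuka.

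Fix $t$, and a valuation ring $R$ of $\overline{k(T)}$ centred at $t$. The $R$-point of $X_K$ lifts to $X$. Let $y$ be arbitrary in case (Ig), and not above $\xbf$ in case (Sht). The lift identifies the completion of $\Vcal$ along $y$ with $\Lambda\hat\otimes_kR$ for a $k[[\varpi]]$-lattice $\Lambda$, in such a way that the valuation and a power of Frobenius are constant. By Dieudonn\'e--Manin, a Frobenius-stable line in a constant isocrystal is defined over $k((\varpi))$. Hence $f_y=uf_0$, with $f_0\in\Lambda$ primitive and $u\in R[[\varpi]]$. Because the zeros of $f_y$ are isolated, $u$ is non-zero modulo $\varpi$ and divides a power of $\varpi$. Thus $u$ is a unit. So $\val_yf_y(t)$ equals its generic value. Taking $y$ above $v$, we also see that the $K_v$-orbit defined by $Q_t$ equals the generic one.

By \eqref{eq-family}, $m_i\deg Q_t$ now exceeds its generic value by $\deg D_t$. Here $D_t=0$ in case (Ig), and in case (Sht) $D_t$ is the zero divisor of $\Lcal_t\to\Vcal_t$ above $\xbf$. In particular $\deg Q_t\geqslant n-c$, so $Q_t$ is the parabolic of maximal degree, and $\deg D_t\leqslant2cm_i$.

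In case (Sht), the divisor $D_t$ is $\Gal(F'/\breve F)$-invariant and agrees with $\sigma^*D_t$ away from the points above the $\bar x$. Each $\sigma$-orbit in $C(k)$ contains at most one leg. So $D_t$ has the same multiplicity at all points above $x$. Since $\deg x>2cm_i$, we conclude that $D_t=0$.
\end{proof}

\section{The Hecke action near the boundary of a truncation}

\begin{lem}\label{lem-approx}
Fix $c$ and a level $\breve K_1$, and let $n$ be large. Let $g\in G(\breve\AA)$ be such that $go$ is $c$-admissible and $h(go)\in\Wcal_i(n,c)$. Let $U$ be the unipotent radical of $Q=Q_i(go)$, and put $\Ucal=U(\breve\AA)\cap g\breve K_1g^{-1}$. Then $U(\breve\AA)=U(\breve F)\,\Ucal$. Moreover $U(\breve F)\cap\Ucal$, a closed subgroup of the automorphism group of the bundle $g$, is connected.
\end{lem}
\begin{proof}
Let $\lambda$ be the sum of the coroots of $U$. The $\lambda$-weights define a filtration of $U$ by subgroups $U^j$ normal in $Q$, whose graded pieces $V_j$ are vector groups with linear $Q$-action. Let $\Lambda_j\subset V_j(\breve\AA)$ be the image of $\Ucal\cap U^j(\breve\AA)$. We claim that $V_j(\breve\AA)=V_j(\breve F)+\Lambda_j$.

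After translating by $G(\breve F)$ we may assume that $Q$ is a fixed parabolic. By the Iwasawa decomposition, $g=g_Qg_1$ with $g_Q\in Q(\breve\AA)$ and $g_1$ in a fixed product of special parahorics. The group $\breve K_1$ contains a normal congruence subgroup of this product. So $\Lambda_j$ contains $g_Q\Lambda$ for a fixed adelic lattice $\Lambda$. Let $\mathcal E$ be the vector bundle on $C_k$ defined by $g_Q\Lambda$. The valuations on its pullback to $C'$ differ by a bounded total amount from those induced by $go$. For the latter, $V_j\otimes F'$ is an iterated extension of lines of degree at least $n-O_c(1)$, by Lem.~\ref{lem-deep}(2). Hence $\mathcal E$ has no non-zero map to the canonical bundle. So $\mathrm H^1(C_k,\mathcal E)=0$, which is the claim.

Descending induction on $j$ gives $U^j(\breve\AA)=U^j(\breve F)(\Ucal\cap U^j(\breve\AA))$. This equality for $j+1$ implies that $U^j(\breve F)\cap\Ucal$ surjects onto $V_j(\breve F)\cap\Lambda_j$.

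At each point of $C(k)$, some apartment contains the facet of the conjugated parahoric and has $Q$ at infinity. So a conjugate of $\lambda(k^\times)$ inside $Q$ normalises the local factor of $\Ucal$. It acts on $V_j$ by scalars, so $\Lambda_j$ is a $k$-subspace. Thus $U(\breve F)\cap\Ucal$ is an iterated extension of vector spaces, and is connected.
\end{proof}

Call $A\subset\RR^\Sigma$ a \emph{lower set} if it is bounded above and stable under decreasing coordinates. Then $X_A=h^{-1}(A)$ is a quasi-compact open. For lower sets $A_0\subset A$ put $\mathrm H(A,A_0)=\Hc(X_A\setminus X_{A_0})$. We write $A+\kappa$ for the translate by $(\kappa,\dotsc,\kappa)$.

\begin{prop}\label{prop-vanishing}
There is a constant $\kappa$, depending only on $e$ and $o$, with the following property. Let $c>0$, and in case (Sht) let the legs have large degree in terms of $c$ and $\kappa$. For large $n$, the map
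\[
e\colon\mathrm H(A,A_0)\to\mathrm H(A+\kappa,A_0+\kappa)
\]
is zero whenever $|\max_jt_j-n|\leqslant c$ for all $t\in A\setminus A_0$.
\end{prop}
\begin{proof}
\emph{Step 1: choices.} Let $P$ run over representatives of the finitely many $K_v$-orbits of parabolics of $G_{F_v}$ with type in $\Sigma$. Choose a parahoric far out towards $P$ in an apartment, so that it contains $U_P(F_v)\cap(\supp e_v)(\supp e_v)^{-1}$. Let $\breve U$ be the intersection of this parahoric with $U_P(\breve F_v)$, and let $U^0=\breve U^\sigma$. By \eqref{eq-cusp},
\begin{equation}\label{eq-average}
\int_{U^0}e(u^{-1}g)\,du=0\qquad(g\in\JJ).
\end{equation}
Define a level $\breve K'\subset\breve K$ by replacing $\breve K_v$ with a deep congruence subgroup of the chosen parahoric, and let $\Omega'$ be the corresponding set in \eqref{eq-points}. Then $N=\breve U/(\breve U\cap\breve K')$ is a connected unipotent group over $\FF_q$. It acts on $\Bun_{\breve K'}$, and $U^0$ acts on $X_{K'}$ through $N(\FF_q)$. Let $\kappa_0$ bound the change of $h$ under $\supp e$ and under all the sets $U^0\supp e$.

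\emph{Step 2: the case $A\setminus A_0\subset\Wcal_i(n,c)$.} We show that the map vanishes with the shift $\kappa_0$. Put $S=X_{A+\kappa_0}\setminus X_{A_0+\kappa_0}$. For $P$ of type $i$, let $S_P\subset S$ be the locus where $\mathrm q$ lies in the $\breve K'_v$-orbit of $P$. It is open and closed by Lem.~\ref{lem-constant}, and the $K$-translates of the sets $S_P$ cover $S$.

We claim that $S_P$ is $U^0$-stable and that $U^0$ acts trivially on $\Hc(S_P)^{K'}$. Grant this, and let $\xi\in\mathrm H(A,A_0)$. The restriction of $e\xi$ to $S_P$ equals its average over $U^0$, which is zero by \eqref{eq-average}. Since $e\xi$ is $K$-invariant, it vanishes.

To prove the claim, consider the $N(\FF_q)$-invariant map $X_{K'}\to[\Bun_{\breve K'}/N]$. Take a point of $S_P/K'$ and represent it by $(b_0,g)$ with $g_v^{-1}Qg_v=P$, where $Q=Q_i(go)$. Consider the variety
\[
T=\{b\in G(\breve F)\mid g^{-1}b\sigma(g)\in\breve U\Omega'\},
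\]
which parametrises isomorphisms with bounded poles between two fixed bundles. The $v$-component of $g^{-1}b\sigma(g)$ defines a morphism $\pi\colon T\to N$. The fibre through our point is
\[
\widetilde T=\{(b,u)\in T\times N\mid\pi(b)=u\sigma(u)^{-1}\},
\]
where $(b,u)$ maps to $(b,gu)\in X_{K'}(k)$. By Lem.~\ref{lem-deep}(4), all these points have the same $h$ and the same $Q$, so they lie in $S_P/K'$. Thus $S_P/K'$ is a union of fibres. By base change, it remains to show that $N(\FF_q)$ acts trivially on $\Hc(\widetilde T,\Fcal)$.

Choose $\breve K_1\subset\breve K'$ as in Lem.~\ref{lem-cutoff}. The algebraic group $H=U_Q(\breve F)\cap g\breve U\breve K_1g^{-1}$ acts on $T$ by left multiplication. The complex $\Fcal$ comes from an $H$-equivariant complex on $T$, since in case (Sht) the map from $T$ to the local Hecke stack is $H$-invariant. The morphism $\pi$ is equivariant for the natural homomorphism $H\to N$. By Lem.~\ref{lem-approx}, this homomorphism is surjective with connected kernel. Hence the cohomology sheaves of $\mathrm R\pi_!\Fcal$ are constant. Now $\Hc(\widetilde T,\Fcal)$ is the cohomology of the pullback of $\mathrm R\pi_!\Fcal$ along the Lang map of $N$. Translations act trivially on $\Hc(N)$ because $N$ is connected. This proves the claim.

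\emph{Step 3: the general case.} Number $\Sigma$ as $\{1,\dotsc,l\}$, and put
\[
A_i=A_0\cup\{t\in A\mid t_j<n-c\text{ for all }j>i\}.
\]
Then $A_0\subset A_1\subset\dots\subset A_l=A$ and $A_i\setminus A_{i-1}\subset\Wcal_i(n,c)$. By Step 2 and the long exact sequence, $e$ maps the image of $\mathrm H(A_i,A_0)$ into the image of $\mathrm H(A_{i-1}+\kappa_0,A_0+\kappa_0)$. Repeat this $l$ times, with $c+l\kappa_0$ in place of $c$. Since $e^l=e$, we may take $\kappa=l\kappa_0$.
\end{proof}

The proposition remains true if $\kappa$ is increased. From now on, in case (Sht) the legs are assumed to have large degree in terms of $\varphi$, $e$ and $o$. This excludes only finitely many places. Write $\mathrm H(n)=\Hc(X^{<n})$.

\begin{cor}\label{cor-finite}
After increasing $\kappa$, the following hold for all large $n$.
\begin{enumerate}
\item The space $e\Hc(X)$ lies in the image of $\mathrm H(n)^K$. In particular, $e$ and $\varphi$ have finite rank.
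\item The map $e\colon\mathrm H(n)\to\mathrm H(n+\kappa)$ kills the kernel of $\mathrm H(n)\to\Hc(X)$.
\end{enumerate}
\end{cor}
\begin{proof}
For large $m$, the operator $e$ is zero as a map
\[
\Hc(X^{<m}\setminus X^{<m-1-\kappa})\to\Hc(X^{<m+\kappa}\setminus X^{<m-1}).
\]
So if an $e$-invariant class in $\Hc(X)$ comes from $\mathrm H(m)$, it comes from $\mathrm H(m-1)$. This gives (1).

For (2), let $\xi\in\mathrm H(n)$, and suppose that $\xi'=e\xi\in\mathrm H(n+\kappa)$ vanishes in $\mathrm H(m)$ for some $m\geqslant n+2\kappa+1$. The image of $\xi'$ in $\mathrm H(m-1-\kappa)$ is the boundary of a class on $X^{<m}\setminus X^{<m-1-\kappa}$. So $e\xi'$ vanishes in $\mathrm H(m-1)$. But $e\xi'=\xi'$ in $\mathrm H(n+2\kappa)$. By descending induction, $\xi'$ vanishes in $\mathrm H(n+2\kappa+1)$. Now replace $\kappa$ by $2\kappa+1$.
\end{proof}

\section{The Lefschetz trace formula}\label{sect-lefschetz}

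We use Varshavsky's generalisation of Fujiwara's theorem.

\begin{thm}[{\cite[Thm.~1.2.2]{Va05}, \cite[Thm.~2.3.2]{Va07}}]\label{th-varshavsky}
Let $(c_1,c_2)\colon\mathcal C\to Y\times Y$ be a correspondence of separated $k$-schemes of finite type and $U\subset Y$ an open subset, all defined over a finite field. Assume that $c_1$ is proper over $U$ and that $c_2$ is quasi-finite over $U$. Assume also that each point of $Y\setminus U$ has an open neighbourhood $V$ such that no point of $\mathcal C$ maps to $(V\cap U)\times(V\setminus U)$. Then for $s\gg0$ the correspondence $(\Fr^sc_1,c_2)$ has finitely many fixed points over $U$. For every complex $\mathcal A$ vanishing outside $U$ and every $u\colon c_{2!}(\Fr^sc_1)^*\mathcal A\to\mathcal A$, the trace of $u$ on $\Hc(Y,\mathcal A)$ is the sum of the traces of $u$ on the stalks at these points.
\end{thm}

\subsection{The truncated Lefschetz number}
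Choose $K_1\subset K$ such that $X^{<n}_{K_1}$ is a scheme, and lift each of its $k$-points $\zeta$ to $X$. Put
\[
\Lef^{<n}(\varphi,s)=\vol(K_1)\sum_{\zeta\in X^{<n}_{K_1}(k)}\ \sum_{\substack{g\in\JJ/K_1\\ \Fr^s(\zeta g)\in\zeta K_1}}\varphi(g)\tr(g\times\Fr^s\mid\Fcal_\zeta).
\]
This is the sum of the naive local terms in $X^{<n}$. It does not change when $K_1$ is shrunk.

\begin{thm}\label{th-lefschetz}
Let $\varphi$ be supercuspidal at $v$. For every large $n$, and all $s$ large in terms of $n$, the sum above has only finitely many terms with $\varphi(g)\ne0$, and
\[
\tr(\varphi\times\Fr^s\mid\Hc(X))=\Lef^{<n}(\varphi,s).
\]
\end{thm}
\begin{proof}
Increase $\kappa$ so that it also bounds the change of $h$ under $\supp\varphi$, and put $m=l+2$. We work at a level $K_1$ for which $Y=X^{<n+m\kappa}_{K_1}$ is a separated scheme. For $0\leqslant j\leqslant m$ and $i\in\Sigma$ put
\[
U_j=X_{K_1}^{<n+j\kappa},\qquad E_{i,j}=U_j\cap\{h_i\geqslant n-(m-j)\kappa\}.
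\]
Write $U=U_0$, $E_i=E_{i,0}$ and $Z_i=E_{i,m}$, so that $Y\setminus U=\bigcup_iZ_i$. All these sets are defined over $\FF_{q^r}$.

\emph{Step 1: separating $E_i$ from $Z_i$.} By Lem.~\ref{lem-constant}, $h_i$ is locally constant on the closed subset $\{h_i\geqslant n-m\kappa\}$ of $Y$. We have $h_i<n$ on $E_i$ and $h_i\geqslant n$ on $Z_i$. So the closure of $E_i$ in $Y$ misses $Z_i$. Take any compactification $\bar Y$ of $Y$ over $\FF_{q^r}$, and blow up the intersections of the closures $\bar E_i$ and $\bar Z_i$ in turn. The centres lie outside $Y$. We may thus assume
\begin{equation}\label{eq-disjoint}
\bar E_i\cap\bar Z_i=\emptyset\qquad(i\in\Sigma).
\end{equation}
Put $\bar Z=\bigcup\bar Z_i$. Let $\Fcal_U$ and $\Fcal_Y$ be the extensions by zero to $\bar Y$. They form a distinguished triangle $\Fcal_U\to\Fcal_Y\to\Fcal_Y|_{\bar Z}$.

\emph{Step 2: modifying the correspondence.} We use the notation of \S\ref{hecke} with $S=\bar Y$. Then $\Fcal_Y=\mathrm R(\Delta_Y)$ for the diagonal $\Delta_Y\subset Y\times\bar Y$. Define
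\begin{align*}
W_j&=\textstyle\bigcup_iE_{i,j}\times\bar Z_i,\\
\Gamma_1&=\{(\zeta,\zeta')\in U_1\times Y\mid\zeta\in\zeta'\supp\varphi\},\\
\Gamma_0&=\{(\zeta,\zeta')\in U_0\times Y\mid\zeta\in\zeta'\supp\varphi\,\supp e\}.
\end{align*}
The sets $W_j$ and $\Gamma_j$ are closed in $U_j\times\bar Y$, the latter because they are finite over $U_j$. We obtain maps
\[
\mathrm R(\Gamma_0\cup W_0)\xrightarrow{\ e\ }\mathrm R(\Gamma_1\cup W_1)\xrightarrow{\ \varphi\ }\Fcal_Y .
\]
We claim that the second map vanishes on $\bar Z$. Over $\bar Z$, the set $\Gamma_1$ is contained in $W_1$. Since $\varphi=\varphi*e^l$, the restricted map factors as
\[
\mathrm R(W_1)\xrightarrow{e}\mathrm R(W_2)\xrightarrow{e}\cdots\xrightarrow{e}\mathrm R(W_{l+1})\xrightarrow{\varphi}\mathrm R(W_m)\to\Fcal_Y|_{\bar Z}.
\]
For $\emptyset\ne\Sigma'\subset\Sigma$, consider the stratum of points that lie in $\bar Z_i$ exactly for $i\in\Sigma'$. On it, each arrow $e$ is the constant map given by
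\[
\mathrm R\Gamma_c\Big(\bigcup_{i\in\Sigma'}E_{i,j},\Fcal\Big)\to\mathrm R\Gamma_c\Big(\bigcup_{i\in\Sigma'}E_{i,j+1},\Fcal\Big).
\]
This is zero by Prop.~\ref{prop-vanishing}. Grouping the strata by $|\Sigma'|$ filters $\bar Z$ by closed subsets in $l$ steps. A map of complexes that vanishes on an open subset factors through the restriction of its source to the closed complement. By induction, a composite of $l$ maps that each vanish on all strata is zero. This proves the claim.

Hence $\varphi$ lifts to a map $u'\colon\mathrm R(\Gamma_1\cup W_1)\to\Fcal_U$. Let $\mathcal C$ be the closure of $\Gamma_0\cup W_0$ in $\bar Y\times\bar Y$. Then
\[
u=u'\circ e\colon\ c_{2!}c_1^*\Fcal_U=\mathrm R(\Gamma_0\cup W_0)\longrightarrow\Fcal_U
\]
is a cohomological correspondence. Over $U$ it agrees with the Hecke correspondence $\varphi*e=\varphi$.

\emph{Step 3: local terms.} We check the hypotheses of Thm.~\ref{th-varshavsky} for $\mathcal C$ and $U\subset\bar Y$. The map $c_1$ is proper. The set $c_2^{-1}(U)$ misses the closure of $W_0$, and is contained in a Hecke correspondence that is finite over $U$. Given a point of $\bar Y\setminus U$, use \eqref{eq-disjoint} to choose a neighbourhood $V$ that for each $i$ misses $\bar E_i$ or $\bar Z_i$. A point of $\mathcal C$ in $U\times(\bar Y\setminus U)$ lies in $\Gamma_0\cup W_0$, and hence in some $E_i\times\bar Z_i$. So it does not lie in $V\times V$. We conclude that for $s\gg0$ the fixed points in $U$ are finite in number, and
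\[
\tr(u\circ\Fr^s\mid\Hc(U,\Fcal))=\Lef^{<n}(\varphi,s).
\]

\emph{Step 4: global terms.} Let $\iota\colon\Hc(U,\Fcal)\to\Hc(X)$ be the natural map. By construction $\iota\circ u=\varphi\circ\iota$. On cohomology, $u$ factors through $e\colon\Hc(U,\Fcal)\to\Hc(U_1,\Fcal)$. So $u$ kills the Frobenius-stable subspace $\ker\iota$, by Cor.~\ref{cor-finite}(2). The trace of $u\circ\Fr^s$ therefore equals the trace of $\varphi\times\Fr^s$ on the image of $\iota$. This image contains $\varphi\Hc(X)$, by Cor.~\ref{cor-finite}(1).
\end{proof}

\section{Elliptic terms of the trace formula}\label{sect-elliptic}

\subsection{Setup}
From now on we are in case (Ig), and $G$ is simply connected. By \cite[\S5.6]{HK}, we have $X(k)=\bigsqcup_bJ_b(F)\backslash\JJ$, where $b$ runs over the $\sigma$-conjugacy classes in $G(\breve F)$ that localise to $\bbf$. Here we choose $g_b\in G(\breve\AA)$ with $g_b^{-1}b\sigma(g_b)=\bbf$, and use it to view $J_b(F)$ as a discrete subgroup of $\JJ$.

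A \emph{pair} $(b,a)$ consists of such a $b$ and an element $a\in J_b(F)$ up to conjugacy. Write $I(F)$ for the centraliser of $a$ in $J_b(F)$. For the point $\zeta$ given by $y\in\JJ$, the set $\{g\mid\zeta g\in\zeta K_1\}$ is the union of the cosets $y^{-1}ayK_1$ with $a\in J_b(F)$. This union is disjoint when $\zeta$ has no automorphisms at level $K_1$. Hence
\begin{equation}\label{eq-count}
\Lef^{<n}(\varphi,s)=\sum_{(b,a)}\int_{I(F)\backslash\JJ}\mathbf 1_{X^{<n}}(y)\,\varphi^{(s)}(y^{-1}ay)\,dy .
\end{equation}

For $s\gg0$ the support of $\varphi^{(s)}$ consists of acceptable elements \cite[Lem.~7.9]{HK}. If $a$ is semisimple and acceptable, then its centraliser $I$ in $J_b$ is a connected reductive group, and its centraliser in $\JJ$ is $I(\AA)$ \cite[Lem.~7.11]{HK}.

Call a parabolic subgroup of $G_{\breve F}$ \emph{stable} if it is $b\sigma$-stable and contains $a$. The proper stable parabolics are the simplices of a simplicial complex $\Delta$, whose vertices are those with type in $\Sigma$. Its realisation is the fixed locus of $\Gal(F'/\breve F)$, $b\sigma$ and $a$ in the spherical building of $G_{F'}$. It is therefore convex. If some stable parabolic has no stable opposite, then $\Delta$ contracts along geodesics to an interior point of the corresponding simplex.

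We call $(b,a)$ \emph{inseparable} if $a$ is not semisimple and yet every stable parabolic has a stable opposite.

\begin{lem}\label{lem-insep}
If $p$ does not divide the order of the Weyl group $W$, there are no inseparable pairs.
\end{lem}
\begin{proof}
Let $a=a_sa_u$ be the Jordan decomposition over $\overline F$, with $a_u\ne1$. For large $m$, the element $a^{p^m}=a_s^{p^m}$ lies in a maximal torus $T$ defined over $F^s$, and hence so does $a_s$. The image of $a_s$ in $T/W$ is that of $a$, so it is $F^s$-rational. As $p\nmid|W|$, the residue extensions of $T\to T/W$ are separable. Thus $a_s\in T(F^s)$. By uniqueness, $a_u$ lies in $G(\breve F)$ and is fixed by $b\sigma$.

Since $G$ is simply connected and $[\breve F:\breve F^p]=p$, the element $a_u$ lies in the unipotent radical of a parabolic over $\breve F$ \cite[Thm.~2]{Gi}. By \cite[Thm.~2.5, Prop.~3.1]{BT} there is then a canonical such parabolic $Q$. Being canonical, it is stable. A stable opposite would contain $a_u$, but it meets $U_Q$ trivially.
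\end{proof}

\subsection{Truncating the Euler--Poincar\'e function}
Let $w\notin\xbf\cup\{v\}$, let $\Bcal=\Bcal(G,F_w)$, and fix a closed chamber $\mathfrak c$, which is a fundamental domain for $G(F_w)$. For a point or open cell $\tau$ inside a facet, let $e_\tau$ be the normalised characteristic function of its stabiliser. The Euler--Poincar\'e function \cite[\S2]{Ko} is
\begin{equation}\label{eq-EP}
\varphi_{\EP,w}=\sum_{\tau\subset\mathfrak c}(-1)^{\dim\tau}e_\tau ,
\end{equation}
summed over facets. The sum is unchanged if we use the open cells of a polyhedral subdivision of $\mathfrak c$ instead.

Let $(o^w,t)$ be the base point with $w$-component $t\in\Bcal$. Apartments of $\Bcal$ map affinely into apartments over $F'_y$. So by \eqref{eq-val}, for any $g\in G(\breve\AA)$ and any $Q$, the function $t\mapsto\deg(L_Q,g(o^w,t))$ is concave. On $\mathfrak c$ it is a minimum of rational affine functions which, up to adding integers, belong to a fixed finite set. Subdivide $\mathfrak c$ along the hyperplanes where these functions take integer values, and extend the subdivision equivariantly to $\Bcal$. For integers $n$, all the sets $\{t\mid\deg(Q,g(o^w,t))\geqslant n\}$ are then convex subcomplexes.

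Let $\varphi=\varphi^w\varphi_{\EP,w}$ be supercuspidal at $v$. For each cell $\tau\subset\mathfrak c$ choose a rational point $t_\tau\in\tau$. Apply Thm.~\ref{th-lefschetz} to $\varphi^we_\tau$ with the base point $(o^w,t_\tau)$, using the same large integer $n$ for all $\tau$.

To write down the result, fix a pair $(b,a)$ and $y\in\JJ^w$. Put
\[
z(t)=g_by(o^w,t),\qquad \partial_y=\{t\in\Bcal^a\mid\max_ih_i(z(t))\geqslant n\},\qquad\Gamma_y=I(F)\cap yK^wy^{-1}.
\]
The group $\Gamma_y$ acts on the pair of complexes $(\Bcal^a,\partial_y)$ with finite stabilisers, which fix cells pointwise. By \eqref{eq-count} and \eqref{eq-EP}, for $s\gg0$ we have $\tr(\varphi^{(s)}\mid\Hc(X))=\sum_{(b,a)}L(b,a)$, where
\begin{align}
L(b,a)&=\vol(K^w)\sum_{y\in I(F)\backslash\JJ^w/K^w}\varphi^{w,(s)}(y^{-1}ay)\,\varepsilon_n(y),\label{eq-L}\\
\varepsilon_n(y)&=\sum_{\tau\in\Gamma_y\backslash(\Bcal^a\setminus\partial_y)}\frac{(-1)^{\dim\tau}}{|\mathrm{Stab}_{\Gamma_y}(\tau)|}.\notag
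\end{align}
Only finitely many $(b,a,y,\tau)$ with $\varphi^{w,(s)}(y^{-1}ay)\neq0$ occur.

\begin{lem}\label{lem-tits}
The following holds for all integers $n\geqslant n_0$, with $n_0$ independent of $s$, $(b,a)$ and $y$. Suppose $\varphi^{w,(s)}(y^{-1}ay)\ne0$ and $\Bcal^a\ne\emptyset$. Then the cellular chain complex $C_*(\Bcal^a,\partial_y)$ is isomorphic to the cone of $C_*(\Delta)\to\CC$ in the derived category of $\CC\Gamma_y$-modules.
\end{lem}
\begin{proof}
For $t\in\Bcal^a$, let $\Delta_t\subset\Delta$ be the full subcomplex on the vertices $Q$ with $\deg(Q,z(t))\geqslant n$. It depends only on the cell of $t$, and is empty unless $t\in\partial_y$.

Let $t\in\partial_y$ and $z=z(t)$. We first show that $\Delta_t\neq\emptyset$. Choose $i$ with $h_i(z)$ maximal, so that Lem.~\ref{lem-deep} applies. The element $b\sigma$ moves $z$ a bounded distance. So does $a^{-1}(b\sigma)^{rs}$, uniformly in $s$. Indeed, $(b\sigma)^{rs}z=g_by\fbf^s(o^w,t)$, while $a$ fixes $t$ and $y^{-1}ay\in\fbf^s\supp\varphi^w$. By Lem.~\ref{lem-deep}(3), $Q_i(z)$ is stable, so it is a vertex of $\Delta_t$.

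Next we show that $\Delta_t$ is contractible. On the cone over the spherical building of $G_{F'}$, define $\phi(\chi)=\langle\chi,d_B(z)-n\rho_B^\vee\rangle$ for $\chi$ dominant with respect to $B$. By \eqref{eq-bruhat}, on an apartment $X^*(T)_\RR$ we have
\[
\phi(\chi)=\min_{B\supset T}\langle\chi,d_B(z)\rangle-n\max_{B\supset T}\langle\chi,\rho_B^\vee\rangle .
\]
So $\phi$ is concave, and $\phi(\chi)+\phi(-\chi)<0$ for $\chi\neq0$. The subset $\{\phi\geqslant0\}$ of $\Delta$ is therefore convex and contains no antipodal points, so it is contractible. As $\phi$ is linear on each simplicial cone, this subset deformation retracts onto $\Delta_t$.

Finally, for a simplex $Q$ of $\Delta$ put $H_Q=\{t\in\Bcal^a\mid Q\in\Delta_t\}$. This is a convex subcomplex. It is non-empty for the following reason. The parabolic $Q$ defines a parabolic of $G_{F_w}$ containing $a$. So $a$ fixes a ray from a point of $\Bcal^a$ towards the interior of the corresponding facet at infinity. Along this ray, the degree of each vertex of $Q$ tends to infinity.

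The two projections of $\bigcup_QH_Q\times Q\subset\partial_y\times\Delta$ thus have contractible fibres over each cell. They induce equivariant quasi-isomorphisms on cellular chains. Since $\Bcal^a$ is contractible, the lemma follows.
\end{proof}

\begin{thm}\label{th-elliptic}
Let $\varphi=\varphi^w\varphi_{\EP,w}$ be supercuspidal at $v$. For $s\gg0$,
\[
\tr(\varphi^{(s)}\mid\Hc(X))=\sum_{\substack{(b,a)\text{ semisimple,}\\\text{elliptic at }w}}\vol\big(I(F)\backslash I(\AA)\big)O^\JJ_a(\varphi^{(s)})+\sum_{(b,a)\text{ inseparable}}L(b,a).
\]
Both sums are finite. The second is zero if $p\nmid|W|$, or if $\varphi^{(s)}$ is supported on semisimple elements at some place.
\end{thm}
\begin{proof}
We compute $L(b,a)$, and may assume $\Bcal^a\neq\emptyset$. Let $y$ be as in Lem.~\ref{lem-tits}. The complex $C_*(\Bcal^a,\partial_y)$ is a bounded complex of direct sums of projective modules $\CC[\Gamma_y/H]$, with $H$ finite. Tensor it with the group von Neumann algebra of $\Gamma_y$. L\"uck's dimension function is additive in exact sequences and direct sums, and gives $\CC[\Gamma_y/H]$ the dimension $1/|H|$ \cite[Ch.~6]{Lu}. So whenever the sum $\varepsilon_n(y)$ converges absolutely, it depends only on the class of the complex in the derived category. By Lem.~\ref{lem-tits}, it depends only on the action of $\Gamma_y$ on $\Delta$. We write it as $\varepsilon(\Gamma_y)$. The same applies to a subgroup $\Gamma'$ of finite index, and counting cells gives $\varepsilon(\Gamma')=[\Gamma_y:\Gamma']\,\varepsilon(\Gamma_y)$.

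\emph{Case 1: $(b,a)$ is neither semisimple nor inseparable.} Then $\Delta$ is contractible. So $\varepsilon(\Gamma_y)=0$ and $L(b,a)=0$.

\emph{Case 2: $a$ is semisimple and the centre of $I$ contains a split torus $A\ne1$.} Let $\bar I$ be the closure of $I(F)$ in $I(\AA^w)$. The groups $\Gamma_y$ are commensurable, so
\[
\varepsilon(\Gamma_y)=\varepsilon_0/\vol(\bar I\cap yK^wy^{-1})
\]
for a constant $\varepsilon_0$. Suppose $\varepsilon_0\ne0$. Since $\varepsilon(\Gamma_y)$ is invariant under $I(F)$-conjugation, $\bar I$ is unimodular. The finite sum \eqref{eq-L} is then the absolutely convergent integral $\varepsilon_0\int_{\bar I\backslash\JJ^w}\varphi^{w,(s)}(y^{-1}ay)\,dy$. This is a multiple of the orbital integral over $I(\AA^w)\backslash\JJ^w$.

The orbital integral at $v$ vanishes. Indeed, $I_{F_v}$ lies in the centraliser of $A$, which is a Levi factor of a proper parabolic of $G_{F_v}$. On the unipotent radical of that parabolic, $u\mapsto a^{-1}u^{-1}au$ is a bijection with constant Jacobian. Now use the Iwasawa decomposition and \eqref{eq-cusp}. So $L(b,a)=0$.

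\emph{Case 3: $a$ is semisimple and the centre of $I$ is anisotropic.} Now $I(F)\backslash I(\AA)$ has finite volume, and the class of $a$ in $\JJ$ is closed. So the integrals in \eqref{eq-count} for the functions $\varphi^we_\tau$ converge absolutely without truncation. Hence $\varepsilon_{n'}(y)$ converges absolutely for every integer $n'\geqslant n$, and equals $\varepsilon(\Gamma_y)$. Keeping $s$ fixed and letting $n'\to\infty$, dominated convergence gives
\[
L(b,a)=\int_{I(F)\backslash\JJ}\varphi^{(s)}(y^{-1}ay)\,dy=\vol\big(I(F)\backslash I(\AA)\big)O_a^\JJ(\varphi^{(s)}).
\]
By \cite[Thm.~2]{Ko}, a semisimple orbital integral of $\varphi_{\EP,w}$ vanishes unless $a$ is elliptic at $w$. This part of \emph{loc.~cit.} holds in characteristic $p$; \emph{cf.}~\cite[\S10.1]{HK}.

The last assertion follows from Lem.~\ref{lem-insep} and \eqref{eq-L}.
\end{proof}

\begin{rmk}\label{rmk-counterexample}
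The inseparable terms can be non-zero. Let $D$ be the division algebra over $F$ with invariants $\pm1/2p$ at $v,w$ and $0$ elsewhere. Let $G=\mathrm{SL}_1(D)$ and $\bbf=1$. Choose a separable quadratic extension $E/F$ in which $v$ and $w$ do not split. Choose $a_0\in E$ of norm $1$ with a simple zero at some split place. The field $E(a)$ with $a^p=a_0$ has degree $2p$ and stays a field at $v$ and $w$, so it embeds in $D$. Then $a\in G(F)$ is not semisimple.

The groups $G(F_v)$ and $G(F_w)$ are compact. So $\varphi_{\EP,w}$ is a positive constant, and the constant function on $G(F_v)$ is a supercuspidal matrix coefficient. Choose the other components so that $\varphi\geqslant0$ and $\varphi(a)>0$. Since $G(F)\backslash G(\AA)$ is compact, the trace of $\varphi$ is a sum of non-negative terms over all conjugacy classes. It strictly exceeds the sum over the semisimple ones.
\end{rmk}

\section{The second basic identity}

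\subsection{Transfer of functions}
Assume that $\xbf\neq\emptyset$ and that $G$ is quasi-split at each $x\in\xbf$. The Newton point of $b_x$ is conjugate to an $F_x$-rational one. It defines a parabolic $P_x=M_xN_x$ with positive weights on $\Lie N_x$, and $J_{b_x}$ is an inner form of $M_x$. Write $G_\xbf$, $J$, $P$, $M$, $N$ for the products over $\xbf$ of the groups of $F_x$-points, and $\delta_P(m)=|\det(\mathrm{Ad}(m)\mid\Lie N)|$. We view $\fbf$ as a central element of both $J$ and $M$. It contracts $N$.

Let $\varphi_\xbf\in C_c^\infty(J)$ have regular semisimple support. A \emph{transfer} of $\varphi_\xbf$ is a function $\varphi^*_\xbf\in C_c^\infty(M)$ with regular semisimple support and the same stable orbital integrals, these being zero on classes that do not come from $J$. Transfers exist. Indeed, the map to the adjoint quotient is submersive on the regular semisimple locus, and every stable class of $J$ occurs in the quasi-split group $M$ \cite[Lem.~8.1]{HK}. We write $(\pi_\xbf)_N$ for the unnormalised Jacquet module.

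\begin{thm}\label{th-sbi}
Let $\varphi^\xbf\in C_c^\infty(G(\AA^\xbf))$ be supercuspidal at $v$, with $w$-component $\varphi_{\EP,w}$. Let $\varphi_\xbf$ and $\varphi_\xbf^*$ be as above. Then
\[
\tr(\varphi^\xbf\varphi_\xbf\mid\Hc(X))=\sum_\pi m(\pi)\tr(\varphi^\xbf\mid\pi^\xbf)\,\tr\big(\varphi_\xbf^*\mid(\pi_\xbf)_N\otimes\delta_P^{-1}\big),
\]
a finite sum over the cuspidal representations of $G(\AA)$.
\end{thm}
\begin{proof}
Put $\varphi=\varphi^\xbf\varphi_\xbf$. The first step is the stabilisation argument of \cite{Ko}, and the other two follow \cite[Ch.~V]{HT} and \cite{Sh}.

\emph{Step 1: stabilisation.} For $s\gg0$ the support of $\varphi^{(s)}_\xbf$ is regular semisimple in $G$. So Thm.~\ref{th-elliptic} has no inseparable terms. Group the remaining pairs by the image $c$ of $a$ in the $F$-points of the adjoint quotient of $G$. The centraliser $I$ is an $F$-torus $T$ depending only on $c$, and it is anisotropic at $w$.

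Fix such a $c$, and suppose that it lifts to some $a\in G(\breve F)$. Otherwise it contributes nothing, for any $\bbf$. Tori have trivial $\mathrm H^1$ over $\breve F$ and over its completions. So there is $b_0\in G(\breve F)$ with $b_0\sigma(a)b_0^{-1}=a$, and $t\mapsto(tb_0,a)$ identifies the group $\mathrm B(F,T)$ of $\sigma$-conjugacy classes with the set of isoshtukas equipped with an automorphism above $c$. In the same way, the conjugacy classes above $c$ in the $x$-component of $\JJ$ form a subset $\mathcal S_x\subset\mathrm B(F_x,T)$, for each $x\in|C|$.

The classification of $\sigma$-conjugacy classes in tori \cite{HK21} gives $\mathrm B(F_x,T)=X_*(T)_{\Gal(F_x^s/F_x)}$ and an exact sequence
\[
0\to\ker^1(F,T)\to\mathrm B(F,T)\to\bigoplus_x\mathrm B(F_x,T)\to X_*(T)_{\Gal(F^s/F)}\to0 .
\]
Thus a conjugacy class of $\JJ$ above $c$ comes from a pair if and only if its image in the last group is zero. In that case it comes from $|\ker^1(F,T)|$ pairs.

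As $T$ is anisotropic at $w$, every isoshtuka at $w$ with an automorphism above $c$ has trivial Newton point. It is then trivial, because $G$ is simply connected. So $\mathcal S_w$ is the whole finite group $\mathrm B(F_w,T)$, which surjects onto $X_*(T)_{\Gal(F^s/F)}$. The orbital integral of $\varphi_{\EP,w}$ equals $\vol(T(F_w))^{-1}$ on all of $\mathcal S_w$ \cite[Thm.~2]{Ko}. Summing over $\mathcal S_w$ first, we obtain
\begin{equation}\label{eq-stable}
\tr(\varphi^{(s)}\mid\Hc(X))=\sum_c\frac{\vol(T(F)\backslash T(\AA))\,|\ker^1(F,T)|}{|X_*(T)_{\Gal(F^s/F)}|}\;SO^\JJ_c(\varphi^{(s)}).
\end{equation}
Here $SO_c^\JJ$ is the sum of the orbital integrals over all classes above $c$. Neither the range of summation nor the coefficients depend on $\bbf$.

\emph{Step 2: comparison with $\bbf=1$.} Let $M^+\subset M$ be the open set of $G$-regular semisimple elements whose eigenvalues on each $\Lie N_x$ have absolute value less than $1$. For $s\gg0$ it contains the support of $\varphi_\xbf^{*(s)}$. For $m\in M^+$, the group $P$ is the unique parabolic of its type that contains the parabolic contracted by $m$. The opposite of $P$ is recovered from $m^{-1}$ in the same way. It follows that elements of $M^+$ that are conjugate, or stably conjugate, in $G_\xbf$ are so in $M$. It also follows that every stable conjugate of $m$ in $G_\xbf$ is conjugate into $M^+$.

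In particular $G_\xbf\times^MM^+\to G_\xbf$ is an open embedding. So there is a function $f_s\in C_c^\infty(G_\xbf)$, supported in its image, with $O^{G_\xbf}_m(f_s)=O^M_m(\varphi_\xbf^{*(s)})$ for $m\in M^+$. It has the same stable orbital integrals as $\varphi_\xbf^{(s)}$.

For $\bbf=1$, the Frobenius twist is trivial, and the Igusa variety is $G(F)\backslash G(\AA)$ by the Hasse principle. The function $\varphi^\xbf f_s$ maps its cohomology into the cusp forms. Applying \eqref{eq-stable} to $\bbf$ and to $1$ gives
\[
\tr(\varphi^{(s)}\mid\Hc(X))=\sum_\pi m(\pi)\tr(\varphi^\xbf\mid\pi^\xbf)\tr(f_s\mid\pi_\xbf).
\]
On $M^+$ the characters of $\pi_\xbf$ and $(\pi_\xbf)_N$ agree, by Casselman's theorem; see \cite[Thm.~7.4]{MS} for a proof in all characteristics. On $M^+$ the Weyl discriminants satisfy $|D_G|=\delta_P^{-1}|D_M|$. So the Weyl integration formula gives
\[
\tr(f_s\mid\pi_\xbf)=\tr\big(\varphi_\xbf^{*(s)}\mid(\pi_\xbf)_N\otimes\delta_P^{-1}\big).
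\]
This proves the theorem for $\varphi^{(s)}$ with $s\gg0$.

\emph{Step 3: removing the twist.} By Jacquet's lemma, only representations $\pi$ of bounded level contribute, with a bound independent of $s$. There are finitely many of them. On the other side, $e\Hc(X)$ is finite-dimensional. Since $\fbf$ is central and invertible, both sides, as functions of $s\in\mathbb Z$, are finite sums $\sum c_\lambda\lambda^s$ with $\lambda\ne0$. They agree for $s\gg0$, and hence for $s=0$.
\end{proof}

\begin{rmk}
By linear independence of characters of $G(\AA^{\xbf,w})$, the identity holds separately for each irreducible representation of that group that is supercuspidal at $v$. Its right hand side depends only on the stable orbital integrals of $\varphi_\xbf$. So the corresponding character of $J$ in the cohomology of the Igusa variety is stable on the regular semisimple set.
\end{rmk}

\end{document}
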